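\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage{paralist}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ideal}[1]{{\langle#1\rangle}}
\newcommand{\com}[1]{[\![#1]\!]}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Var}{Var}

\begin{document}

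\title[Singularities are determined by their automorphism groups]{Analytic singularities are determined by\\their abstract automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that any isomorphism of abstract groups between the embedded automorphism groups of two reduced analytic germs, or between the automorphism groups of two normal singularities, is induced by a unique holomorphic or antiholomorphic isomorphism.
The singularities need not be isolated, algebraic or quasihomogeneous.
The main step is a congruence subgroup theorem for the automorphism group of an arbitrary irreducible germ.

The result carries reconstruction theorems of Hauser and M\"uller \cite{HM93,HM94} from the Lie algebra to the group, and extends a theorem of Cerveau and D\'eserti \cite[Thm.7.7]{CD22} on $(\CC,0)$ to singular germs of any dimension.
\end{abstract}

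\subjclass{32S05, 32M17, 17B66, 20E36}

\keywords{singularity, automorphism group, congruence subgroup, logarithmic vector field}

\maketitle

Let $A=\OO_{X,0}$ be an analytic domain, that is, the local ring of a reduced and irreducible complex analytic germ $X$.
We always assume $d=\dim X\ge1$ and write $\mm$ for the maximal ideal and $\hat A$ for the completion of $A$.
By $\Aut(A)$ and $\Der(A)$ we mean the $\CC$-linear automorphisms and derivations of $A$.
Each ideal $I\subseteq\mm$ defines a \emph{congruence subgroup}
\[
\Gamma(I)=\{g\in\Aut(A)\mid ga\equiv a\bmod I\text{ for all }a\in A\},
\]
and we call a subgroup of $\Aut(A)$ \emph{large} if it contains $\Gamma(I)$ for some $I\ne0$.
Besides $\Aut(A)$ itself, the main examples are the embedded automorphism groups
$\Aut_\fa=\{g\in\Aut(\OO_n)\mid g\fa=\fa\}$ of ideals $0\ne\fa\subseteq\mm$ in $\OO_n=\CC\{x_1,\dots,x_n\}$.
For a hypersurface $\fa=\ideal{f}$ we write $\Aut_f$.

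Our aim is to determine how much of a singularity is recorded in these groups.
Starting from K.~Saito's work \cite{Sai71}, their reductive subgroups were studied in \cite{Mue86,HM89}, and Schulze \cite{Sch07} identified the maximal tori of $\Aut_f$ with the maximal multihomogeneity of a formal or algebraic $f$.
These subgroups are often trivial.
The whole Lie algebra is known to carry more information.
Following Omori \cite{Omo80}, Hauser and M\"uller recovered embedded germs from their tangent vector fields \cite{HM93}, and isolated hypersurface singularities of dimension at least $3$ from the topological Lie algebra $\Der(A)$ \cite{HM94}.
Siebert \cite{Sie96} treated normal varieties.

For abstract groups, the models are the theorems of Whittaker \cite{Whi63} and Filipkiewicz \cite{Fil82} on manifolds, whose proofs use maps with small support.
For analytic germs the only earlier result we know of is \cite[Thm.7.7]{CD22}, which says that $\Aut(\OO_1)$ has outer automorphism group of order $2$.
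Its proof uses a classification of maximal abelian subgroups that is special to one variable.
We prove the following.

\begin{thm}[rigidity of automorphism groups]\label{T1}
Let $A$ and $B$ be normal analytic domains and let $G\subseteq\Aut(A)$ and $H\subseteq\Aut(B)$ be large.
For every isomorphism of abstract groups $\Phi:G\to H$ there is a unique $\CC$-linear or $\CC$-antilinear ring isomorphism $\theta:A\to B$ such that $\Phi(g)=\theta g\theta^{-1}$ for all $g\in G$.
\end{thm}

The consequences for singularities are drawn in Corollary \ref{C1}.
The main difficulty is that $\Phi$ is not assumed to respect any topology.
It is overcome by the next result, which does not require normality.

\begin{thm}[congruence subgroup property]\label{T2}
Let $A$ be an analytic domain and $0\ne I\subseteq\mm^2$ an ideal with $\Sing(X)\subseteq\Var(I)$.
Then every nontrivial subgroup $N\subseteq\Aut(A)$ that is normalized by $\Gamma(I)$ contains $\Gamma(I^m)$ for some $m$.
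\end{thm}

In $\Aut(\OO_n)$ commutators can be produced by linearizing a contraction, see \cite[Thm.A]{CD22}.
Most singularities have no contraction.
Instead we first find elements of $N$ that preserve the fibres of a projection to $\CC^{d-1}$, by a nonlinear form of the cyclic vector trick for difference equations.
We then show that, modulo $N$, every small automorphism along the fibres can be replaced by one defined on a larger domain.
This step is modelled on Mather's proof of perfectness of diffeomorphism groups \cite{Mat74}, and it uses a variant of Forstneri\v c's splitting lemma \cite[Thm.4.1]{For03}.

We begin with some formulas.
Any $\xi\in\Der(A)$ is a holomorphic vector field on $X$ and has a local flow $\phi^s$.
If $\xi(A)\subseteq\mm^2$, then $\exp(t\xi)\in\Aut(A)$ for all $t\in\CC$, and $\xi$ is the $\mm$-adic logarithm of $\exp(\xi)$.
For arbitrary $\xi$ and $u\in\mm^2$, the \emph{shift} $S_\xi(u)$ is the pullback by $Q\mapsto\phi^{u(Q)}(Q)$, that is,
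\begin{equation}\label{E1}
S_\xi(u)a=\sum_{l\ge0}u^l\,\xi^l(a)/l!.
\end{equation}
It is an automorphism since it is the identity modulo $\mm^2$.
If $u\in I$ or $\xi\in I\Der(A)$, then $S_\xi(u)\in\Gamma(I)$.
For fixed $\xi$ and $S=S_\xi$ we have $S(v)S(u)=S(v*u)$ and $S(v)^{-1}=S(\bar v)$, where
\begin{equation}\label{E2}
v*u=v+S(v)u,\qquad\bar v=-S(\bar v)v.
\end{equation}
Multiplying $\xi$ by $b\in A$ only changes the time along its orbits, so
\begin{equation}\label{E3}
S_{b\xi}(u)=S_\xi\Bigl(\sum_{j\ge1}u^j\,(b\xi)^{j-1}(b)/j!\Bigr).
\end{equation}
For $b\in\mm^2$ the same formula with the constant $u=t$ gives $\exp(tb\xi)$.

For derivations $\xi,\eta,\zeta$ and an element $a$ of any commutative ring, the rule $[a\eta,\zeta]=a[\eta,\zeta]-\zeta(a)\eta$ yields
\[
[a^2\xi,[\eta,\zeta]]-2[a\xi,[a\eta,\zeta]]+[\xi,[a^2\eta,\zeta]]=-2\zeta(a)\bigl(\xi(a)\eta+\eta(a)\xi\bigr).
\]
Identities of this kind go back to \cite{Gra78,Jor86}, see also \cite{BF16}.
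Let $\OO_d=\CC\{x_1,\dots,x_d\}\subseteq A$ be a Noether normalization and $\partial_1,\dots,\partial_d$ the extensions of the partial derivatives to the fraction field of $A$.
Taking $a=x_j$, $\xi=c\partial_j$ and $\eta=cr\partial_i$ with $c,r\in A$ shows that the map
\begin{equation}\label{E4}
\zeta\mapsto c^2r\,\zeta(x_j)\,\partial_i
\end{equation}
is a sum of operators $\ad(\xi')\ad(\eta')$ with $\xi'\in cA\partial_j$ and $\eta'\in cA\partial_i$.

Finally let $R$ be the completion of $A$ along an ideal $0\ne I\subseteq\mm^2$.
By flatness, $\Der(R)=R\otimes_A\Der(A)$.
For $j\ge2$, let $\fd_j$ be the Lie algebra of derivations of $R$ with values in $I^jR$, and $\hat\Gamma_j$ the group of automorphisms of $R$ that are the identity modulo $I^jR$.
If $\xi\in\fd_j$ and $g\in\hat\Gamma_j$, then $\xi$ and $g-1$ map $I^kR$ to $I^{k+j-1}R$.
So $\exp:\fd_j\to\hat\Gamma_j$ is bijective, and $\hat\Gamma_j/\hat\Gamma_k$ is the Campbell--Hausdorff group of the nilpotent Lie algebra $\fd_j/\fd_k$.
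Again by flatness, $\fd_j\cap\Der(A)$ is dense in $\fd_j$.
Hence $\hat\Gamma_j=\varprojlim_k\Gamma(I^j)/\Gamma(I^k)$.

\begin{lem}\label{L1}
Let $0\ne I\subseteq\mm^2$ be an ideal.
\begin{asparaenum}[a.]
\item A linear or antilinear ring automorphism $\vartheta$ of $A$ that commutes with $I\Der(A)$ or with $\Gamma(I)$ is the identity.
\item If an ideal $J\ne0$ is stable under $\Gamma(I)$, then $\Var(J)\subseteq\Var(I)\cup\Sing(X)$.
\end{asparaenum}
\end{lem}

\begin{proof}
If $\vartheta$ commutes with $\exp(\xi)$ for $\xi\in I\Der(A)$, then it commutes with $\xi$.
If it commutes with $\xi\ne0$ and with $a\xi$, then $\vartheta(a)=a$.
This proves a.

In b, the ideal $J$ is stable under $\exp(t\xi)$ for $\xi\in I\Der(A)$.
Being $\mm$-adically closed, it is stable under $\xi$.
By coherence, at a smooth point outside $\Var(I)$ its stalk is stable under all partial derivatives.
This stalk is nonzero since $X$ is irreducible, so it is the unit ideal.
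\end{proof}

For a subgroup $N\subseteq\Aut(A)$, let $M_N\subseteq\Der(A)$ be the submodule generated by all $\zeta$ with $S_\zeta(\mm^2)\subseteq N$.
The ideal $I_N=\mm^2\cdot\Ann(\Der(A)/M_N)$ is stable under the normalizer of $N$, because $gS_\zeta(u)g^{-1}=S_{g\zeta g^{-1}}(gu)$.

\begin{lem}[fragmentation]\label{L2}
We have $\Gamma(I_N^m)\subseteq N$ for some $m$.
\end{lem}

\begin{proof}
We may assume $I=I_N\ne0$.
Choose generators $\zeta_1,\dots,\zeta_l$ of $M_N$ with $S_{\zeta_i}(\mm^2)\subseteq N$.
For $t_1,\dots,t_l\in\mm^2$ put
\[
\Sigma(t)=\sum_\alpha\frac{t^\alpha}{\alpha!}\,\zeta_1^{\alpha_1}\cdots\zeta_l^{\alpha_l}=S_{\zeta_1}(u_1)\cdots S_{\zeta_l}(u_l)\in N,
\]
where the $u_i\in\mm^2$ are defined recursively by $t_i=S_{\zeta_1}(u_1)\cdots S_{\zeta_{i-1}}(u_{i-1})u_i$.
Evaluated on generators of $\mm$, the condition $\Sigma(t)=g$ is a finite system of analytic equations for $t$.
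By Artin's Approximation Theorem \cite[Thm.1.2]{Art68}, a formal solution of such a system agrees with a convergent one to any given order.
So it suffices to find a solution with $t_i\in I^2R$.

By the Artin--Rees Lemma there is $c\ge1$ with $\fd_j\subseteq I^{j-c}\sum_iR\zeta_i$ for all $j>c$.
Let $g\in\Gamma(I^{2c+1})$.
Suppose that $t_i\in I^{c+1}R$ and $h=\Sigma(t)^{-1}g\in\hat\Gamma_j$ with $j\ge2c+1$, which holds initially for $t=0$.
Write $\log h=\sum_it_i'\zeta_i$ with $t_i'\in I^{j-c}R$.
Then for all $a\in R$
\[
ga=\Sigma(t)ha\equiv\Sigma(t)a+\sum_it_i'\zeta_ia\equiv\Sigma(t+t')a\mod I^{j+1}R.
\]
Iterating gives the required solution.
\end{proof}

From here to the end of Lemma \ref{L6}, let $I$ and $N$ be as in Theorem \ref{T2}.
A \emph{family in $N$} is a $\CC\{t\}$-automorphism $g_t$ of $A\{t\}=\OO_{X\times\CC,0}$ with $g_0=1$ that specializes to an element of $N$ for every small $t$.
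If $g_t=1+t^\nu\eta+O(t^{\nu+1})$ with $\nu\ge1$, we call $\eta\in\Der(A)$ \emph{tangent} to $g_t$.
Let $1\ne g\in N$.
By Lemma \ref{L1}.a, $\eta_0=g\zeta g^{-1}-\zeta\ne0$ for some $\zeta\in I\Der(A)$, and $\eta_0$ is tangent to the family $g\exp(t\zeta)g^{-1}\exp(-t\zeta)$ in $N$.

Fix a Noether normalization $\OO_d\subseteq A$, the corresponding finite map $\pi:X\to\CC^d$, and a primitive element $\omega\in A$ of the extension of fraction fields.
Every nonzero ideal of $A$ has nonzero intersection with $\OO_d$.
So there is a multiple $0\ne p\in\OO_d$ of the discriminant of $\omega$ such that
\[
p\in I,\qquad p\in\ideal{\eta_0x_1,\dots,\eta_0x_d},\qquad p\partial_1,\dots,p\partial_d\in\Der(A).
\]
Over $p\ne0$ the map $\pi$ is an unramified covering whose sheets are separated by $\omega$.
After a linear coordinate change, $p$ does not vanish identically on any coordinate axis.
We put
\[
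x'=(x_1,\dots,x_{d-1}),\qquad z=x_d,\qquad\xi=p\partial_d,\qquad S=S_\xi.
\]
Then $\xi z=p$ and $\xi p\in pA$, and the group $S(pA)\subseteq\Gamma(I)$ normalizes $N$.
We abbreviate $\{b,v\}=b\,\xi v-v\,\xi b$, so that $[b\xi,v\xi]=\{b,v\}\xi$.

\begin{lem}[reduction to one direction]\label{L3}
Let $\gamma:A\to\CC\{\tau\}$ parametrize a branch of the curve $\Var(x')\subseteq X$.
Then there is a family in $N$ that fixes $x'$ and has a tangent $\eta$ with $\gamma(\eta z)\ne0$.
\end{lem}

\begin{proof}
We have $\gamma(x')=0$ and $\gamma(p)\ne0$.
For $0\le k<d$, let $\nn_k$ be the set of tangents to families in $N$ that fix $x_1,\dots,x_k$.
Substituting $\lambda t^l$ for $t$ and multiplying families shows that $\nn_k$ is a vector space.
Taking commutators with $\exp(t\zeta)$ shows that it is stable under $\ad\zeta$ for $\zeta\in p^2A\partial_i$, $i>k$.
We prove by induction on $k$ that $\gamma(\eta x_j)\ne0$ for some $\eta\in\nn_k$ and some $j>k$.
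For $k=0$ we take $\eta_0$.

Assume the claim for some $k\le d-2$ and put $y=x_{k+1}$, $\partial=\partial_{k+2}$ and $q=p^4\eta(x_j)$.
By \eqref{E4}, $qA\partial_{k+1}\subseteq\nn_k$.
For $e=q$ or $e=q(1+x_{k+2})$, both $\gamma(e)$ and $\gamma(p\partial e)$ are nonzero.
Choose a family $g_t$ in $N$ that fixes $x_1,\dots,x_k$ and has tangent $e\partial_{k+1}$.
Put $g=g_t$, $F=gy$ and $c=p^2\partial F\in pA$.
Since $g_t^ly=y+lt^\nu e+O(t^{\nu+1})$, we can fix a small $t\ne0$ such that
\begin{equation}\label{E5}
\gamma(c),\ \gamma(gc),\ \gamma(gy),\ \gamma(g^2y)\ne0.
\end{equation}

Let $f_1,\dots,f_d$ be obtained from $x_1,\dots,x_d$ by replacing $x_{k+2}$ with $F$.
The dual derivations are $\partial'_{k+2}=\partial/\partial F$ and $\partial_i'=\partial_i-(\partial_iF)\partial'_{k+2}$ for $i\ne k+2$, so $c\partial_i'\in\Der(A)$.
On $X\times\CC^d$, with coordinates $\lambda$ on the second factor, consider the holomorphic vector field
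\[
\Theta=\sum_i\lambda_i\Bigl(c^2\partial_i'-2c\,\partial_i'(c)\sum_l\lambda_l\partial_{\lambda_l}\Bigr).
\]
It vanishes on $\lambda=0$ and satisfies $\Theta(f_i)=c^2\lambda_i$ and $\Theta(c^2\lambda_i)=0$.
Hence $\exp(s\Theta)f_i=f_i+sc^2\lambda_i$.
Put $\eps=c^3g^{-1}(c^3)\,yF$.
Both $\eps$ and $g\eps$ are divisible by $c^3F$.
In $\exp(s\Theta)a$, for $a\in A$, substitute $\lambda_{k+1}=\eps/c^2$, $\lambda_{k+2}=g(\eps)/c^2$ and $\lambda_i=0$ otherwise.
This defines a family $h_s$ in $\Gamma(cA)\subseteq\Gamma(I)$ that fixes $x_1,\dots,x_k$ and satisfies
\[
h_sy=y+s\eps,\qquad h_sF=F+s\,g\eps.
\]
Thus $h_sgy=gh_sy$, and the family $h_s^{-1}g^{-1}h_sg$ in $N$ fixes $x_1,\dots,x_{k+1}$.

Its derivative at $s=0$ is $\zeta=g^{-1}\delta g-\delta\in\nn_{k+1}$, where $\delta=\eps\partial'_{k+1}+g(\eps)\partial'_{k+2}$.
Since $\delta\in F\Der(A)$, the derivation $g^{-1}\delta g$ takes values in $yA\subseteq\ker\gamma$.
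So $\gamma(\zeta F)=-\gamma(g\eps)$, which is nonzero by \eqref{E5}.
As $p\zeta F=\sum_{j>k+1}\zeta(x_j)\,p\partial_jF$, the claim follows for $k+1$.
\end{proof}

\begin{lem}[approximation of shifts]\label{L4}
There are $m,\nu\ge1$ and $e_0,e_1\in A\{t\}$ such that $S(w_0)$ and $S(w_1)$ are families in $N$, where
\[
w_i=t^\nu\bigl(p^mz^i+t\,p^{m+1}e_i\bigr).
\]
\end{lem}

\begin{proof}
Call $w=\sum_{j\ge1}b_jt^j\in A\{t\}$ \emph{$M$-admissible} if $b_j\in p^{\lceil j/M\rceil}A$ for all $j$.
By \eqref{E1} and \eqref{E2}, the $M$-admissible series form a group under $*$.
Let $\fl\subseteq pA$ be the set of all $b$ for which some $w=t^\nu b+O(t^{\nu+1})$ is admissible for some $M$ and $S(w)$ is a family in $N$.
As before, $\fl$ is a vector space, and commutators with $S(tb')$ show that $\{b',\fl\}\subseteq\fl$ for $b'\in pA$.
Let $\fb$ be the ideal generated by $\fl$.
Then $p^4\fb\subseteq\fl$ by \eqref{E4}.
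Moreover $\fb$ is stable under $p\xi$, because $p\xi b=\{p,b\}+b\,\xi p$.

For a branch $\gamma$ of $\Var(x')$, let $g$ be the member of the family in Lemma \ref{L3} for a small $t\ne0$.
Since $g$ fixes $x'$, we have $g\xi g^{-1}=e\partial_d$ with $e\in A$, and $e$ tends to $p$ as $t\to0$.
Put $b=p\,g^{-1}(p^2)$ and $b'=g(p)\,p\,e$.
Then $b,b'\in pA$ and $g(b\xi)g^{-1}=b'\xi$.
By \eqref{E3}, the family
\[
g\exp(sb\xi)g^{-1}\exp(-sb\xi)=\exp(sb'\xi)\exp(-sb\xi)
\]
in $N$ is the shift by a $1$-admissible series, so $b'-b\in\fl$.
Replacing $b$ by $zb$ gives $g(z)b'-zb\in\fl$.
Hence $(gz-z)b'\in\fb$, and for small $t\ne0$ this element is not killed by $\gamma$.

So $\Var(\fb)$ contains no branch of $\Var(x')$, and $A/\fb$ is finite over $\CC\{x'\}$.
In a Noetherian $\QQ$-algebra, a derivation that preserves an ideal preserves its associated primes \cite[Thm.1]{Sei67}.
For a minimal prime $\fp$ of $\fb$, the derivation induced by $p\xi$ on the domain $A/\fp$ kills $\CC\{x'\}$ and is therefore zero.
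Thus $p^2=p\xi z\in\fp$.
It follows that $p^mA\subseteq\fl$ for some $m\ge1$.

Let $b=p^mz^i$ and let $w=t^\nu b+O(t^{\nu+1})$ be $M$-admissible with $S(w)$ a family in $N$.
We remove the unwanted terms by Richardson extrapolation.
Suppose that $w\equiv t^\nu b+t^jb_j$ modulo $\ideal{p^{m+1},t^{j+1}}$ for some $j>\nu$.
Choose $\lambda,\mu\in\CC$ with $\lambda^\nu+\mu^\nu=1$ and $\lambda^j+\mu^j=0$.
The series $w$ lies in the $\xi$-stable ideal $\ideal{p^m,pt^j}$, whose square is contained in $\ideal{p^{m+1},t^{j+1}}$.
Therefore
\[
w(\lambda t)*w(\mu t)\equiv w(\lambda t)+w(\mu t)\equiv t^\nu b\mod\ideal{p^{m+1},t^{j+1}}.
\]
The left side is again $M$-admissible, starts with $t^\nu b$, and defines a family in $N$.
We repeat this for all $j\le Mm$.
The remaining coefficients lie in $p^{m+1}A$ by admissibility.
Substituting powers of $t$, we obtain the same $\nu$ for $i=0,1$.
\end{proof}

We now pass from germs to functions on fixed domains.
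Let $D_r\subseteq\CC$ be the open disc of radius $r$ about $0$.
Choose a small $r>0$ and then a small open ball $W\subseteq\CC^{d-1}$ about $0$ such that
\begin{asparaenum}[1.]
\item $\pi$ is finite, and $\omega$, $\xi$ and, for small $t$, also $e_0,e_1$ are holomorphic, over a neighborhood of $\overline W\times\overline D_{3r}$,
\item $p\ne0$ for $x'\in\overline W$ and $r/2\le|z|\le3r$, and
\item $|p(x',z)^{m+1}/p(0,z)^{m+1}-1|<1/2$ for $x'\in\overline W$ and $|z|=r$.
\end{asparaenum}
Both $r$ and $W$ can be taken arbitrarily small.
Constants $C$ below depend only on these data and on the exponent $j$.

For an open set $U$ with $\overline D_{r/2}\subseteq U\subseteq D_{3r}$, put $X_U=\pi^{-1}(W\times U)$ and let $\BB(U)$ be the Banach space of bounded holomorphic functions on $X_U$.
The maximum principle on the curves $x'=\mathrm{const}$ gives $\|u\|\le C\|p^ju\|$.
So the subspace $\BB_j(U)=p^j\BB(U)$ is closed and consists of all elements divisible by $p^j$.
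For $j\ge1$ and $u\in\BB_j(U)$, the germ of $u$ at $0$ defines an element $S(u)\in\Gamma(I)$.

Let $U_\delta$ be the set of centers of closed discs of radius $\delta$ contained in $U$.
We only use $\delta>0$ so small that $U_\delta$ still contains $\overline D_{r/2}$.
The flow $\phi^s$ of $\xi$ preserves $x'$ and moves $z$ by at most $C|s|$.
So Cauchy's inequalities for $s\mapsto u\circ\phi^s$ give $\|\xi^lu/l!\|_{U_\delta}\le(C/\delta)^l\|u\|_U$.
Thus, after enlarging $C$, the series \eqref{E1} defines $S(v)u=u\circ\phi^v\in\BB(U_\delta)$ for $u\in\BB(U)$ and $v\in\BB(U_\delta)$ with $\|v\|\le\delta/C$.
If also $v\in\BB(U)$ and $\|v\|_U\le\delta/C$, the contraction principle solves $\bar v=-S(\bar v)v$ in $\BB(U_\delta)$.
These operations are holomorphic maps of Banach spaces, preserve divisibility by $p^j$, and satisfy
\begin{equation}\label{E6}
\begin{aligned}
\|S(v)u\|&\le\|u\|,&\|S(v)u-u\|&\le C\|u\|\|v\|/\delta,\\
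\|\bar v\|&\le\|v\|,&\|\bar v+v\|&\le C\|v\|^2/\delta.
\end{aligned}
\end{equation}
Note that forming $v*u$ shrinks the domain of $u$, but not that of $v$.

\begin{lem}[splitting]\label{L5}
Let $U^1,\dots,U^L\subseteq D_{2r}$ be open sets containing $\overline D_{r/2}$, let $U$ be their intersection, let $j\ge1$, and let $\delta>0$ be small.
Then there are holomorphic maps $u\mapsto u_l\in\BB_j(U^l_\delta)$, defined near $0\in\BB_j(U)$ and vanishing at $0$, such that $S(u)=S(u_1)\cdots S(u_L)$.
\end{lem}

\begin{proof}
By induction we may assume $L=2$, and it suffices to obtain $3\delta$ in place of $\delta$.
We first split additively.
Choose smooth functions $0\le\chi_l\le1$ with compact support in $U^l$ such that $\chi_l=1$ on $U^l_\eps$ and $|d\chi_l|\le C/\eps$.
Where $|z|>r/2$, any $u\in\BB(U)$ can be written as $\sum_ic_i(x',z)\omega^i$, with $i$ less than the degree of $\pi$ and with holomorphic $c_i$ bounded by $C\|u\|$.
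Let $\tilde c_i$ be the Cauchy transform in $z$ of $c_i\chi_2\,\partial_{\bar z}\chi_1$.
It is holomorphic in $x'$ and solves $\partial_{\bar z}\tilde c_i=c_i\chi_2\,\partial_{\bar z}\chi_1$.
Then $a=\sum_i\tilde c_i\omega^i$ is holomorphic over $U^1_\eps$, and $b=\chi_1\chi_2u-a$ is holomorphic over $U^2_\eps$.
Applying this to $u/p^j$, we find for $u\in\BB_j(U)$ functions depending linearly on $u$ with
\[
a\in\BB_j(U^1_\eps),\quad b\in\BB_j(U^2_\eps),\quad u=a+b\text{ over }U_\eps,\quad\|a\|,\|b\|\le C\|u\|/\eps.
\]

Now let $\delta_k=(1-2^{-k})\delta$, $\eps_k=2^{-k}\delta/8$ and $u^{(0)}=u$.
Given $u^{(k)}\in\BB_j(U_{\delta_k})$, split it as $a_k+b_k$ using the sets $U^l_{\delta_k}$ and $\eps=\eps_k$.
By \eqref{E6},
\[
u^{(k+1)}=\bar a_k*u^{(k)}*\bar b_k\in\BB_j(U_{\delta_{k+1}}),\qquad\|u^{(k+1)}\|\le C\eps_k^{-3}\|u^{(k)}\|^2.
\]
For small $\|u\|$, induction shows that all steps are defined and $\|u^{(k)}\|\le16^{-k}\|u\|$.
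So $a_k$ and $\bar b_k$ have norm at most $C8^{-k}\|u\|/\delta$ over $U^1_\delta$ and $U^2_\delta$, respectively.

Put $\alpha_k=a_0*\dots*a_k$ and $\beta_k=\bar b_0*\dots*\bar b_k$.
As $\alpha_k=\alpha_{k-1}+S(\alpha_{k-1})a_k$, the $\alpha_k$ converge in $\BB_j(U^1_{2\delta})$ to some $\alpha$, uniformly in $u$.
Likewise the $\beta_k$ converge in $\BB_j(U^2_{2\delta})$ to some $\beta$.
Both limits depend holomorphically on $u$.
The equality of germs $u*\beta_k=\alpha_k*u^{(k+1)}$ yields $u*\beta=\alpha$, and we take $u_1=\alpha$ and $u_2=\bar\beta$.
\end{proof}

\begin{lem}\label{L6}
With $m$ as in Lemma \ref{L4}, we have $S(p^{2m+1}A)\subseteq N$.
\end{lem}

\begin{proof}
Put $j=2m+1$.
We first construct $r_1>r$ and a holomorphic map $T$ from a neighborhood of $0$ in $\BB_j(D_r)$ to $\BB_j(D_{r_1})$ such that
\begin{equation}\label{E7}
T0=0,\qquad S(u)S(Tu)^{-1}\in N.
\end{equation}

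By condition 3 on $W$, the circle $|z|=r$ is covered by closed arcs $K_1,\dots,K_L$ for which there are $\lambda_l\in\CC$ with $\operatorname{Re}(\lambda_lp^{m+1}/z)<0$ on $\overline W\times K_l$.
Let $U^l$ be the complement in $D_{2r}$ of $[1,2]\cdot K_l$, so that $\bigcap_lU^l=D_r$.
For small $\varrho>0$, let $v_l$ be $w_0$ evaluated at a $t$ with $t^\nu=\varrho\lambda_l$.
Then $S(v_l)\in N$ is the pullback by a map $\sigma_l$ that preserves $x'$ and satisfies
\[
z\circ\sigma_l=z+\varrho\lambda_lp^{m+1}+o(\varrho)
\]
uniformly.
For small $\varrho$ it decreases $|z|$ over a fixed neighborhood of $K_l$.
The rest of $\overline D_r$ is a compact subset of $U^l$.
So we can fix $\varrho$ such that $z\circ\sigma_l$ maps $\pi^{-1}(\overline W\times\overline D_r)$ into $U^l$.
By compactness, there is $\delta>0$ such that $\sigma_l$ maps $X_{D_{r+\delta}}$ into $X_{U^l_\delta}$ for all $l$.

For small $u\in\BB_j(D_r)$ take $u_1,\dots,u_L$ from Lemma \ref{L5}.
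By \eqref{E2},
\begin{equation}\label{E8}
v_l*u_l*\bar v_l=S(v_l)\bigl(u_l+S(u_l)\bar v_l-\bar v_l\bigr).
\end{equation}
The function in parentheses lies in $\BB_j(U^l_\delta)$.
So \eqref{E8} defines an element of $\BB_j(D_{r+\delta})$ that depends holomorphically on $u$.
Let $Tu$ be the $*$-product of these elements for $l=1,\dots,L$, restricted to $r_1=r+\delta/2$.
Then $S(Tu)=\prod_lS(v_l)S(u_l)S(v_l)^{-1}$, and \eqref{E7} follows.

Next we approximate the identity by commutators.
Let $r<r_2<r_1$ and write $\com{b,v}=b*v*\bar b*\bar v$.
If $b$ and $v$ are divisible by $p^m$, then $b*v\equiv b+v+b\,\xi v$ and hence $\com{b,v}\equiv\{b,v\}$ modulo $p^{3m}$.
For small $t\ne0$ and small $u\in\BB_j(D_{r_1})$, put
\[
v=\frac{u}{2t^\nu p^{m+1}}\in\BB_m(D_{r_1}),\qquad\Psi u=\com{w_0,zv}*\com{w_1,-v}.
\]
Then $S(\Psi u)\in N$.
We have $3m\ge j$, the terms $\{p^{m+1}e_i,v\}$ are divisible by $p^j$, and
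\begin{equation}\label{E9}
\{p^m,zv\}-\{p^mz,v\}=2p^{m+1}v.
\end{equation}
Therefore $\Psi u$ is divisible by $p^j$.
So $\Psi$ is a holomorphic map from a neighborhood of $0$ in $\BB_j(D_{r_1})$ to $\BB_j(D_{r_2})$, with $\Psi0=0$.

By the formula in \eqref{E8}, the derivative of $v\mapsto\com{w_i,v}$ at $0$ is
\[
v\mapsto S(w_i)(v+v\,\xi\bar w_i)-v=t^\nu\{p^mz^i,v\}+O(t^{\nu+1}),
\]
where the error is measured in the norm of operators $\BB(D_{r_1})\to\BB(D_{r_2})$.
By \eqref{E9}, the derivative $d_0\Psi$ therefore differs from the restriction map by $O(t)$.

Now consider
\[
\Xi u=u*\bigl(\overline{Tu}*\Psi Tu\bigr).
\]
The second factor is defined over a disc of radius greater than $r$.
So $\Xi$ is a holomorphic map from a neighborhood of $0$ in $\BB_j(D_r)$ to the same space $\BB_j(D_r)$.
It satisfies $\Xi0=0$, and $S(\Xi u)\in N$ by \eqref{E7}.
Since $T$ does not depend on $t$, we have $d_0\Xi=1-d_0T+d_0\Psi\circ d_0T=1+O(t)$.
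For small $t\ne0$ the Inverse Function Theorem shows that the image of $\Xi$ contains a neighborhood of $0$.
Hence $S(u)\in N$ for all small $u\in\BB_j(D_r)$.

Finally let $u\in p^jA$ be any germ and $s_0\in\CC$.
By \eqref{E2},
\[
S(s_0u)^{-1}S(su)=S\bigl((s-s_0)u'\bigr),\qquad u'=S(s_0u)^{-1}u\in p^jA.
\]
Choosing $r$ and $W$ with $u'\in\BB_j(D_r)$, we see that this automorphism lies in $N$ for $s$ near $s_0$.
So the coset $S(su)N$ is a locally constant function of $s\in\CC$, and $S(u)\in N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{L6} and \eqref{E3}, we have $p^{2m+2}\partial_d\in M_N$.
The same argument applies to each of the coordinates, so $M_N$ has rank $d$ and $I_N\ne0$.
The ideal $I_N$ is stable under $\Gamma(I)$.
By Lemma \ref{L1}.b and the Nullstellensatz it contains a power of $I$.
Now apply Lemma \ref{L2}.
\end{proof}

Theorem \ref{T2} will turn $\Phi$ into an isomorphism of Lie rings, which need not be $\CC$-linear.
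We therefore need the following variant of the results in \cite{Gra78,HM93,Sie96}.
Recall that $\hat A$ is a normal domain if $A$ is one.
By faithful flatness, the same then holds for the completion $R$ of $A$ along any ideal in $\mm$.

\begin{lem}[rigidity of Lie rings]\label{L7}
Let $R$ and $R'$ be completions of normal analytic domains along proper ideals.
Let $\fg\subseteq\Der(R)$ and $\fg'\subseteq\Der(R')$ be Lie subrings that contain nonzero multiples of $\Der(R)$ and $\Der(R')$, respectively.
Then every isomorphism of Lie rings $\varphi:\fg\to\fg'$ has the form $\varphi(\xi)=\theta\xi\theta^{-1}$ for a ring isomorphism $\theta:R\to R'$.
\end{lem}

\begin{proof}
Let $K$ be the fraction field of $R$ and $V=K\otimes\Der(R)=\bigoplus_iK\partial_i$.
Choose $0\ne c\in R$ with $cR\partial_i\subseteq\fg$ for all $i$.
A differential or bidifferential operator on $V$ with coefficients in $K$ is zero if it vanishes on all arguments of the form $cx^\alpha\partial_i$.
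So the ring $E$ of additive endomorphisms of $\fg$ generated by $\ad\fg$ is a ring of differential operators on $V$.
We claim that
\[
Z=\{P\in E\mid[P,[P,\ad\xi]]=0\text{ for all }\xi\in\fg\}
\]
consists exactly of those $P\in E$ that are multiplications by elements of $K$.
These lie in $Z$ because $[\ad\xi,a]=\xi(a)$ for $a\in K$.

Conversely, let $0\ne P\in Z$ have order $k$ and principal symbol $\sigma$.
This is a matrix of forms of degree $k$ on $V^*$.
The bidifferential operator $(\xi,\zeta)\mapsto P^2[\xi,\zeta]-2P[\xi,P\zeta]+[\xi,P^2\zeta]$ is zero.
Its part of total order $2k+1$ gives
\[
\sigma(\lambda)^2Y-2\sigma(\lambda)Y\sigma(\mu)+Y\sigma(\mu)^2=0,\qquad Y=\mu(u)\cdot1-u\otimes(\lambda-\mu),
\]
for all $u\in V$ and $\lambda,\mu\in V^*$.
Here $\mu$ is the covector for derivatives of $\zeta$, and $\lambda-\mu$ is the one for derivatives of $\xi$.

Suppose $k>0$.
Setting $\mu=0$ gives $\sigma^2=0$, and so $\sigma(\lambda)Y\sigma(\mu)=0$.
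The part of degree $k+1$ in $\lambda$ reads $(\sigma(\lambda)u)\otimes(\lambda\circ\sigma(\mu))=0$, which is impossible for $\sigma\ne0$.
So $k=0$, and $\sigma^2\otimes1-2\sigma\otimes\sigma+1\otimes\sigma^2=0$ because the $u\otimes\lambda$ span all matrices.
If $\sigma$ were not scalar, we could apply to the first factor a linear form with $1\mapsto0$ and $\sigma\mapsto1$, which would show that $\sigma$ is scalar.
This proves the claim.

Summing \eqref{E4} over $i=j$, with $R$ in place of $A$, shows that $c^2R\subseteq Z$.
Each element of $Z$ preserves the nonzero finite module $R\fg$, so it is integral over $R$.
Thus $Z\subseteq R$.
As $R$ is normal and Noetherian, it follows that $K$ is the fraction field of $Z$ and
\[
R=\{a\in K\mid\text{there is }0\ne b\in Z\text{ with }ba^l\in Z\text{ for all }l\ge0\}.
\]
The definition of $Z$ involves only the Lie ring $\fg$.
So $\varphi$ induces a ring isomorphism $\theta$ from $Z$ to its counterpart for $\fg'$.
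This extends to the fraction fields and maps $R$ onto $R'$.
From $[\ad\xi,a]=\xi(a)$ we obtain $\theta(\xi a)=\varphi(\xi)(\theta a)$, first for $a\in Z$ and then for all $a\in K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $G$ is large, $I_G\ne0$.
Let $I$ be the product of a high power of $I_G$ with the ideal of $\Sing(X)$.
Then $I$ is stable under $G$, and $\Gamma(I)\subseteq G$ by Lemma \ref{L2}.
So the $\Gamma(I^j)$ are nontrivial normal subgroups of $G$.
By Theorem \ref{T2}, every nontrivial normal subgroup of $G$ contains one of them.
Choose $J\subseteq B$ for $H$ in the same way.
It follows that $\Phi$ is a homeomorphism for the topologies defined by the $\Gamma(I^j)$ and the $\Gamma(J^j)$, so it extends to the completions.

We mark objects associated with $B$ and $J$ by a prime.
For suitable $m,m'\ge2$ we have $\hat\Gamma'_{m'}\subseteq\Phi(\hat\Gamma_m)\subseteq\hat\Gamma'_2$.
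For each $k$ and large $l$, the map $\Phi$ induces a homomorphism $\hat\Gamma_m/\hat\Gamma_l\to\hat\Gamma'_2/\hat\Gamma'_k$.
By the Mal'cev correspondence \cite[Ch.10]{Khu98}, every homomorphism between the Campbell--Hausdorff groups of nilpotent Lie algebras over $\QQ$ is a homomorphism of these Lie algebras.
Hence $\varphi=\log\circ\,\Phi\circ\exp$ is an isomorphism of Lie rings from $\fd_m$ onto a Lie subring of $\fd'_2$ containing $\fd'_{m'}$.
Lemma \ref{L7} gives a ring isomorphism $\theta:R\to R'$ with $\varphi(\xi)=\theta\xi\theta^{-1}$.
It is continuous for the topologies of the maximal ideals, so it commutes with exponential series.
Thus
\begin{equation}\label{E10}
\Phi(g)=\theta g\theta^{-1}\quad\text{for }g\in\Gamma(I^m).
\end{equation}

If $a\in R$ is killed by $\fd_m$, then it is killed by all $\partial_i$.
The coefficients of its minimal polynomial over $\hat\OO_d$ are then constant, and $a\in\CC$.
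The same holds in $R'$, so $\theta$ restricts to a field automorphism $\kappa$ of $\CC$.

We show next that $\theta(A)=B$.
Let $\xi\in I^m\Der(A)$ and $\eta=\varphi(\xi)$.
By \eqref{E10}, $\exp(\kappa(t)\eta)=\Phi(\exp(t\xi))$.
So $\exp(s\eta)$ preserves $B$ for all $s\in\CC$.
Choose a Noether normalization $\OO_{d'}\subseteq B$ and an $\OO_{d'}$-linear embedding $B\subseteq\OO_{d'}^l$.
By faithful flatness, $\hat B\cap\OO_{d'}^l=B$ inside $\hat\OO_{d'}^l$.
For $b\in B$, the Taylor coefficients $b_\alpha(s)\in\CC^l$ of $\exp(s\eta)b$ are polynomials in $s$.
The closed sets
\[
\{s\in\CC\mid|b_\alpha(s)|\le k^{|\alpha|+1}\text{ for all }\alpha\},\qquad k=1,2,\dots,
\]
cover $\CC$.
By Baire's Theorem, one of them contains a disc, say with center $s_0$.
Cauchy's inequality shows that the derivative $\exp(s_0\eta)\eta b$ at $s_0$ is convergent.
Hence $\eta(B)\subseteq B$.

Now take $\xi\ne0$ and $b\in B$ with $\eta b\ne0$.
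For $a\in A$, the above applied to $a\xi$ gives $\theta(a)\,\eta b\in B$.
So $\theta(a)\in B$ by faithful flatness.
By symmetry, $\theta(A)=B$.

Suppose that $\kappa$ is unbounded on the unit disc, and choose $c_k\in\CC$ with $|c_k|\le1$ and $|\kappa(c_k)|\ge k!$.
For $0\ne a\in\mm$ we get $\sum_k\kappa(c_k)\theta(a)^k=\theta(\sum_kc_ka^k)\in B$.
Restricting to a parametrized curve on which $\theta(a)=\tau^l$ gives a contradiction.
So $\kappa$ is bounded on the unit disc, hence continuous, and it is the identity or complex conjugation.

For arbitrary $g\in G$, applying \eqref{E10} to $h\in\Gamma(I^m)$ and to $ghg^{-1}$ shows that $g^{-1}\theta^{-1}\Phi(g)\theta$ commutes with $\Gamma(I^m)$.
By Lemma \ref{L1}.a it is the identity.
The same lemma gives the uniqueness of $\theta$.
\end{proof}

\begin{rmk}\
\begin{asparaenum}
\item Normality cannot be omitted from Theorem \ref{T1}, since $\CC\{t^2,t^3\}$ and $\CC\{t\}$ have the same automorphism group.
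Neither can convergence, since every field automorphism of $\CC$ acts on $\Aut(\hat\OO_n)$.
\item Suppose that a torus $T\subseteq\Aut_f$ acts diagonally in coordinates $x$.
Then its image under an abstract isomorphism $\Aut_f\to\Aut_{f'}$ is a torus that acts diagonally, with the same weights, in the coordinates $\theta(x)$.
So the maximal multihomogeneity of \cite{Sch07} is an invariant of the abstract group $\Aut_f$.
\item If $X$ has an isolated singularity, Theorem \ref{T2} applies with $I=\mm^2$.
Every proper quotient of the abstract group $\Aut(A)$ is then a quotient of its image in one of the jet groups $\Aut(A/\mm^k)$.
\end{asparaenum}
\end{rmk}

We write $\overline X$ and $\overline\fa$ for the germ and the ideal obtained from $X$ and $\fa$ by conjugating all coefficients.

\begin{cor}[reconstruction of singularities]\label{C1}\
\begin{asparaenum}[a.]
\item Let $\fa\subseteq\OO_n$ and $\fb\subseteq\OO_{n'}$ be nonzero proper radical ideals.
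Then $\Aut_\fa\cong\Aut_\fb$ as abstract groups if and only if $n=n'$ and a coordinate change maps $\fa$ or $\overline\fa$ onto $\fb$.
In particular, $\Aut_f$ determines a reduced $f$ up to contact equivalence and complex conjugation.
\item Let $X$ and $Y$ be normal germs of positive dimension.
Then $\Aut(\OO_{X,0})\cong\Aut(\OO_{Y,0})$ as abstract groups if and only if $Y\cong X$ or $Y\cong\overline X$.
For irreducible germs, an isomorphism of these groups implies the same conclusion for the normalizations.
\item For normal $X$, the outer automorphism group of $\Aut(\OO_{X,0})$ has order $2$ if $X\cong\overline X$ and is trivial otherwise.
In particular, that of $\Aut(\OO_n)$ has order $2$ for every $n\ge1$.
\end{asparaenum}
\end{cor}

\begin{proof}
The ``if'' parts are clear.
In a, Theorem \ref{T1} gives a linear or antilinear isomorphism $\theta:\OO_n\to\OO_{n'}$ with $\Aut_{\theta\fa}=\Aut_\fb$.
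So $\theta\fa$ is stable under $\Gamma(\mm^2\fb)$, and $\Var(\theta\fa)\subseteq\Var(\fb)$ by Lemma \ref{L1}.b.
By symmetry equality holds, and $\theta\fa=\fb$.

For normal germs, b and c follow directly from Theorem \ref{T1}.
If $X$ is only irreducible, $\Aut(\OO_{X,0})$ is a subgroup of the automorphism group of the normalization.
It contains the congruence subgroup of any proper ideal in the conductor, so it is large and Theorem \ref{T1} applies again.
\end{proof}

\end{document}
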